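\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\T}{\bb T}
\newcommand{\E}{\bb E}
\newcommand{\PP}{\bb P}
\newcommand{\Eb}{\bar{\bb E}}
\newcommand{\Pb}{\bar{\bb P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A tagged particle in zero-range processes with condensation]
{A tagged particle in nonequilibrium zero-range processes, through the
condensation transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diffusive limit of a prescribed tagged particle is found for
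symmetric zero-range processes out of equilibrium, in every dimension,
both below and above the critical density. The rate function need only
grow at most linearly and have a limit in $(0,\infty]$. Neither
monotonicity nor a spectral gap is assumed, so condensing models are
included, and the initial configuration is deterministic.

For bounded positive profiles the limit is a diffusion driven by the
solution of a possibly degenerate hydrodynamic equation. When a
singular condensate lies on a saturated background, the limit is a
singular time change of Brownian motion. In dimension one this includes
sticky Brownian motion.
\end{abstract}

\maketitle

\section{Introduction and Results}
\label{sec1}

In a zero-range process, each of the $k$ particles at a site jumps to a
given neighboring site at rate $g(k)/k$. The behavior of $g$ at
infinity separates quite different regimes. When $g$ increases, the
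dynamics is attractive and has a product invariant measure at each
density. When $g$ decreases slowly to a positive limit, as in Evans's
model $g(k)=1+b/k$ with $b>2$ \cite{Ev}, such measures exist only up to
a critical density $\rho_c<\infty$. The excess mass then condenses in
piles of diverging height \cite{GSS,AL}.

This article concerns the motion of one distinguished particle. In
equilibrium its invariance principle is classical \cite{KV,Sa}. Out of
equilibrium, a particle chosen at random can be followed by propagation
of chaos; see \cite{Re} for exclusion and \cite{Ja} for zero-range
processes. A prescribed particle is harder to follow. Jara, Landim and
Sethuraman obtained its limit in dimension one, first for rates of
linear growth \cite{JLS1}, and then for increasing rates which are
bounded or sublinear \cite{JLS2}. See \cite{HLS} for a random
environment. Their local block estimates use spectral gaps, and an
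entropy bound which controls a single site only when $d=1$.

We know of no published result of this kind for zero-range processes in
$d\ge2$, nor for condensing rates in any dimension (the complete graph
is studied in \cite{KG}). For condensing rates, the hydrodynamic limit
is proved in \cite{St} for subcritical profiles, and in \cite{LS} in a
Young measure form.

The purpose of this article is to treat all dimensions and all these
rates together. Above $\rho_c$, the usual replacement scheme breaks
down. The tagged particle spends a positive fraction of its time trapped
in large piles, and its jump rate is not governed by the density in any
box of fixed microscopic size. We show that the traps nevertheless
average out when the profile is bounded (Theorem \ref{th1}). When they
carry a singular measure, they remain visible in the limit (Theorem
\ref{th2}).

Two arguments replace the local block estimates. The first uses the
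potential which the other particles create at the tagged one. It gives
the limit for a particle chosen at random (Theorem \ref{th4}). The
second shows that, after any positive macroscopic time, the prescribed
particle is contiguous to a random one (Theorem \ref{th5}). It rests on
the observation that two copies of the tagged particle, independent
given the unlabeled process, differ by a time-changed simple random
walk.

Several ingredients are borrowed. The $H^{-1}$ estimate of Section
\ref{sec3} adapts the method of \cite{CY,FS}, and the use of Young
measures for condensing rates goes back to \cite{LS}. Coloring particles
to control individual trajectories is as in \cite{Re,QRV}. Two copies in
a common environment are a standard tool for random walks in random
environment \cite{BS}.

\medskip

Fix $d\ge1$ and $T<\infty$. Let $\T=(\bb R/\bb Z)^d$ and
$\T_N=(N^{-1}\bb Z/\bb Z)^d\subset\T$, $N\ge3$. The only assumption on
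the rates is the following.
\begin{itemize}
\item[(G)] $g(0)=0$; there are $g_0,g_1>0$ with $g_0\le g(k)\le g_1k$
for $k\ge1$; and $\varphi_c=\lim_{k\to\infty}g(k)$ exists in
$(0,\infty]$.
\end{itemize}
For $k\ge 1$, put
\[
h(k)=g(k)/k,\qquad w(k)=(k-1)h(k),
\]
and let $w(0)=0$. Note that $w(1)=0$, that $w(k)\ge g_0/2$ for $k\ge2$,
and that $w(k)\to\varphi_c$.

A state of the system is a vector $\mb x\in\T_N^n$ of $n=n(N)$
positions. Let $\eta(y)=\#\{j:x_j=y\}$ and $h_j=h(\eta(x_j))$. For
$z\in\bb Z^d$, let $\mb x^{j,z}$ be obtained by moving particle $j$ by
$z/N$. The process $\mb X_t=(X^1_t,\dots,X^n_t)$, already in diffusive
scale, has generator
\[
\mc L_Nf(\mb x)=N^2\sum_{j=1}^n\sum_{|e|=1}h_j\,
\big[f(\mb x^{j,e})-f(\mb x)\big].
\]
Its occupation numbers $\eta_t$ form the zero-range process, with
empirical measure $\pi^N_t=N^{-d}\sum_x\eta_t(x)\delta_x$. The initial
state is deterministic and the tagged particle is $X_t=X_t^1$. We write
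$\PP$, $\E$ for the law and the expectation.

For functions on $\T_N$, set $\<f\>=N^{-d}\sum_xf(x)$ and
$f*f'(x)=N^{-d}\sum_yf(x-y)f'(y)$. Let $S_a$ be the random walk from
$0$ with generator $\Delta_Nf(x)=N^2\sum_{|e|=1}[f(x+e/N)-f(x)]$, and
define
\[
p_a(x)=N^dP(S_a=x),\qquad K_\eps=\int_0^\eps p_a\,da .
\]
For $a>0$, $p_a$ converges uniformly to the heat kernel $\theta_a$ of
$\Delta$ on $\T$. We assume the following of the initial state.
\begin{itemize}
\item[(I)] $X_0\to y_0\in\T$, and $\pi^N_0$ converges weakly to a finite
measure $m_0$.
\item[(K)] $\omega(\eps):=\limsup_N\max_xK_\eps*\eta_0(x)$ tends to $0$
as $\eps\downarrow0$.
\end{itemize}
The Kato condition (K) excludes piles which would hold the particle for
a macroscopic time at each visit. Since $p_a\le Ca^{-d/2}$ for $a\le1$,
it holds whenever $\<\eta_0^q\>$ is bounded for some $q\ge1$ with
$q>d/2$. In particular, (K) is automatic in $d=1$.

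Let $\mu_\varphi$ be the product measure with marginals
$\mu_\varphi(k)\propto\varphi^k/g(k)!$, where $g(k)!=g(1)\cdots g(k)$,
and let $R(\varphi)$ be its density. Set
$\rho_c=\lim_{\varphi\uparrow\varphi_c}R(\varphi)\le\infty$. Define
\[
\Phi(\rho)=R^{-1}(\rho)\quad\text{for }\rho<\rho_c,\qquad
\Phi(\rho)=\varphi_c\quad\text{for }\rho\ge\rho_c .
\]
We consider two kinds of initial measures, regular and saturated.
\begin{itemize}
\item[(R)] $m_0=\rho_0\,dx$, with $\rho_0$ measurable and
$0<\rho_-\le\rho_0\le\rho_+<\infty$.
\item[(S)] $\rho_c<\infty$, and $m_0\ge\rho_c\,dx$.
\end{itemize}
In case (R) there is no restriction on $\rho_+$. As $\Phi$ is continuous
and nondecreasing, the equation
\begin{equation}
\label{pde}
\partial_t\rho=\Delta\Phi(\rho),\qquad \rho(0,\cdot)=\rho_0,
\end{equation}
has a unique bounded weak solution, and $\rho_-\le\rho\le\rho_+$
\cite{BC,Va}. If $\rho_0$ crosses $\rho_c$, this is a Stefan problem
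and $\rho$ may be discontinuous.

Conditions (G), (I) and (K) are in force from now on. Paths converge
with respect to the uniform topology on $[0,T]$.

\begin{theorem}
\label{th1}
Assume (R). Then $X$ converges in distribution to the solution of
\begin{equation}
\label{sde}
dY_t=\sqrt{\frac{2\,\Phi(\rho(t,Y_t))}{\rho(t,Y_t)}}\;dB_t,
\qquad Y_0=y_0,
\end{equation}
where $B$ is a standard Brownian motion. This solution is unique in law.
\end{theorem}

Thus in the condensed phase the self-diffusion coefficient is
$\varphi_c/\rho$, although the bulk diffusion coefficient $\Phi'(\rho)$
vanishes there.

For the second result, let $\mathsf B$ be the Brownian motion on $\T$
with generator $\Delta$, started at $y_0$. Let
\begin{equation}
\label{pcaf}
\mathsf T(a)=\lim_{\eps\downarrow0}\mathsf T^\eps(a),\qquad
\mathsf T^\eps(a)=\int_0^a\theta_\eps*m_0(\mathsf B_u)\,du ,
\end{equation}
be its additive functional with Revuz measure $m_0$ (cf.\ Lemma
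\ref{l72}).

\begin{theorem}
\label{th2}
Assume (S). Then $X$ converges in distribution to
$Y_t=\mathsf B\big(\mathsf T^{-1}(\varphi_ct)\big)$.
\end{theorem}

In $d=1$, $m_0$ may be any finite measure above $\rho_c\,dx$. For
$m_0=\rho_c\,dx+(\rho-\rho_c)\delta_y$, which is the typical profile in
the supercritical canonical ensemble of Evans's model \cite{GSS,AL},
$Y$ is a Brownian motion sticky at the condensate $y$. In $d\ge2$ the
excess mass may, for instance, be spread over a hypersurface.

To treat both cases together, set
\[
(m_t,\psi(t,\cdot))=\big(\rho(t,x)dx,\ \Phi(\rho(t,\cdot))\big)
\ \text{ in case (R)},\qquad
(m_t,\psi)=(m_0,\varphi_c)\ \text{ in case (S)}.
\]
Then $\partial_tm=\Delta\psi$, and
$0<\psi_-\le\psi\le\psi_+$ for finite constants
$\psi_\pm\le\varphi_c$. Write $\rho^\eps_t=\theta_\eps*m_t$ and
$\psi^\eps_t=\theta_\eps*\psi(t,\cdot)$.

\begin{theorem}
\label{th3}
In either case, the empirical measure seen from the tagged particle,
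$\pi_t^N(X_t+\cdot)$, converges in distribution as a process to
$m_t(Y_t+\cdot)$.
\end{theorem}

By conditioning, the theorems apply to random initial states for which
(I) holds in probability and $\<\eta_0^q\>$ is tight. They therefore
contain the limits for the regular tagged particle in \cite{JLS1,JLS2}
when jumps are symmetric and nearest-neighbor. Those papers also allow
mean-zero jumps of finite range, which are not treated here.

Condition (K) cannot be dropped. Let $d\ge3$, let $g\le\bar g<\infty$,
and add $N^2$ particles at $X_0$. This leaves $m_0$ unchanged. With
probability tending to one, the pile keeps $N^2/2$ particles until time
$1/(8d\bar g)$. Meanwhile the tagged particle leaves it at rate at most
$4d\bar g$, so with probability bounded below it does not move at all.

\medskip

We next state the two main estimates. Let $\Pb$, $\Eb$ refer to the same
process, with $X$ replaced by a particle whose label is uniform on
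$\{1,\dots,n\}$. Write $h_t=h(\eta_t(X_t))$, $w_t=w(\eta_t(X_t))$, and
\[
A_t=\int_0^th_s\,ds,\qquad W_t=\int_0^tw_s\,ds .
\]

\begin{theorem}
\label{th4}
For $0\le t\le T$,
\[
\lim_{\eps\to0}\limsup_{N\to\infty}\Eb\Big|\int_0^t\rho_s^\eps(X_s)\,dA_s
-\int_0^t\psi^\eps_s(X_s)\,ds\Big|=0 .
\]
\end{theorem}

\begin{theorem}
\label{th5}
For each $0<t\le T$ there is a function $\gamma_t(L)$, tending to $0$ as
$L\uparrow\infty$, such that
\[
\E[\Psi]\le\gamma_t(L)+L\,\Eb[\Psi]
\]
for all $N$, all $L$, and all measurable $[0,1]$-valued functions $\Psi$
of $\{\eta_s:0\le s\le T\}$ and $\{X_s:t\le s\le T\}$.
\end{theorem}

\noindent{\it Proofs of Theorems \ref{th1}, \ref{th2} and \ref{th3}.}
The displacement of $X$, lifted to $\bb R^d$, is a martingale with jumps
of size $1/N$ and predictable covariation $2A_t\,{\rm Id}$. Also, $A$ is
$g_1$-Lipschitz. Hence $(X,A)$ is tight under $\PP$ and under $\Pb$.
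Let $Q$ and $\bar Q$ be the limits along a common subsequence. Under
both, the displacement is a continuous martingale with bracket
$2A_t\,{\rm Id}$.

By Theorem \ref{th4}, for $s<t$,
\begin{equation}
\label{limrel}
\int_s^t\rho_v^\eps(X_v)\,dA_v-\int_s^t\psi^\eps_v(X_v)\,dv
\;\longrightarrow\;0\quad\text{in }L^1(\bar Q)\text{ as }\eps\downarrow0 .
\end{equation}
The inequality of Theorem \ref{th5} passes to the limit for continuous
$\Psi$, and then extends to Borel $\Psi$. So, for $s>0$, $Q$ is
absolutely continuous with respect to $\bar Q$ on the $\sigma$-field
generated by $\{X_v,A_v-A_s:v\ge s\}$.

Assume (R). By Proposition \ref{p31}(a), $X_v$ has under $\bar Q$ a
bounded density, proportional to $\rho(v,\cdot)$. Since
$dA_v\le g_1dv$, we may let $\eps\downarrow0$ inside the integrals in
\eqref{limrel}. This gives $dA_v=(\psi/\rho)(v,X_v)\,dv$, $\bar Q$-a.s.
The same identity then holds $Q$-a.s.\ on each $[s,T]$, and so on
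$[0,T]$. Thus $Q$ solves \eqref{sde}, and Lemma \ref{l71} identifies it.

Assume (S). Under $Q$ we may write $X_t=\mathsf B(A_t)$, enlarging the
probability space if necessary. For $s>0$, the convergence
\eqref{limrel} holds in $Q$-probability, and reads
$\mathsf T^\eps(A_t)-\mathsf T^\eps(A_s)\to\varphi_c(t-s)$. By Lemma
\ref{l72}, letting $s\downarrow0$, we get $\mathsf T(A_t)=\varphi_ct$.
As $\mathsf T$ is strictly increasing, $A_t=\mathsf T^{-1}(\varphi_ct)$.

Theorem \ref{th3} follows from these limits and Proposition
\ref{p31}(a). \qed

\medskip

Section \ref{sec2} contains a bound on currents, and Section \ref{sec3}
the global replacement. Section \ref{sec4} gives potential estimates
valid for the prescribed particle. Theorems \ref{th4} and \ref{th5} are
proved in Sections \ref{sec5} and \ref{sec6}. Section \ref{sec7}
contains the two lemmas on the limit processes.

Throughout, (R) or (S) holds and $\eps\le1$. Constants $C$ do not depend
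on $N$, and $o(1)$ refers to $N\uparrow\infty$ with all other parameters
fixed. Note that $n/N^d$ is bounded above and away from zero. Since
$P(S_a=0)$ is at most the corresponding one-dimensional probability,
\begin{equation}
\label{green}
\int_0^{a'}\max_x P(S_a=x)\,da\le\frac{C(a')}{N},\qquad a'<\infty .
\end{equation}

\section{Current estimates}
\label{sec2}

The following lemma takes the place of the spectral gap. Given functions
$\chi_j(t,\mb x)$, piecewise continuous in $t$, and $z\in\bb Z^d$, let
\begin{equation}
\label{curr}
V_t(\mb x)=\sum_{j=1}^nh_j\,\big\{\chi_j(t,\mb x)-\chi_j(t,\mb x^{j,-z})\big\}.
\end{equation}

\begin{lemma}
\label{l21}
Fix $z$ and $B$. If $\mc V$ is a family of at most $2^n$ functions of
the form \eqref{curr} with $|\chi_j|\le B$, then
\[
\frac1n\,\E\max_{V\in\mc V}\Big|\int_0^TV_t(\mb X_t)\,dt\Big|
\le C(B,z)\,\frac{\log N}{N}.
\]
\end{lemma}

\begin{proof}
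Let $\nu$ be the probability measure with
$\nu(\mb x)\propto\prod_y\prod_{k=1}^{\eta(y)}h(k)^{-1}$. The product
$h_j\nu(\mb x)$ does not depend on $x_j$. Hence $\nu$ is reversible,
with Dirichlet form
\[
\mc D(f)=\frac{N^2}2\sum_{j,e}\int h_j\,[f(\mb x^{j,e})-f(\mb x)]^2d\nu .
\]
For the same reason,
\[
\int V_tf^2\,d\nu=\sum_j\int h_j\,\chi_j\,[f(\mb x)^2-f(\mb x^{j,z})^2]\,d\nu .
\]
Decompose $z$ into unit steps and apply the Schwarz inequality, using
$\sum_jh_j\le g_1n$. If $\int f^2d\nu=1$, the last expression is at most
$CN^{-1}\sqrt{n\mc D(f)}$ in absolute value. Therefore the largest
eigenvalues of $\mc L_N\pm NV_t$ are at most $Cn$. By the Feynman--Kac
bound \cite[Lemma A1.7.2]{KL},
\[
\E_\nu\exp\Big\{\pm N\int_0^TV_t(\mb X_t)\,dt\Big\}\le e^{Cn}.
\]
Since $g_0/n\le h(k)\le g_1$ for $1\le k\le n$, every state has
$\nu(\mb x)\ge e^{-Cn\log N}$. So, from our initial state,
$\E\exp\{N\max_V|\int_0^TV_t\,dt|\}\le2^{n+1}e^{Cn\log N}$. Jensen's
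inequality concludes the proof.
\end{proof}

\section{``Global'' replacement}
\label{sec3}

Here we prove the hydrodynamic facts needed later, including above the
critical density. Let $(\tau_x\eta)(z)=\eta(x+z/N)$. Define a measure on
$[0,T]\times\T\times\bb N_0^{\bb Z^d}$ by
\[
\Gamma_N(dt,dx,d\xi)=dt\,\frac1{N^d}\sum_{y\in\T_N}\delta_y(dx)\,
\PP(\tau_y\eta_t\in d\xi).
\]
These measures are tight, because $\xi(z)$ has bounded mean. Their time
marginal is Lebesgue measure. Weak convergence therefore extends to
bounded test functions which are only measurable in $t$, and continuous
in the other variables.

\begin{proposition}
\label{p31}
\begin{itemize}
\item[(a)] $\pi^N_t\to m_t$ in probability, uniformly in $t\le T$.
\item[(b)] $\Gamma_N\to dt\,dx\,\mu_{\psi(t,x)}(d\xi)$, and
$\sup_N\E\int_0^T\<\eta_t\,g(\eta_t)\>dt<\infty$.
\item[(c)] Large piles sit where their jump rate matches $\psi$:
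\[
\lim_{\eps\to0}\lim_{B\to\infty}\limsup_{N\to\infty}
\E\int_0^T\big\<\eta_t\,|w(\eta_t)-\psi^\eps_t|\,\mb 1\{\eta_t>B\}\big\>\,dt=0 .
\]
\end{itemize}
\end{proposition}

\begin{proof}
There are four steps.

\smallskip
\noindent{\it Step 1.}
Let $G=\int_0^\infty(p_a-1)da$, so that $\Delta_NG=1-N^d\mb 1_{\{0\}}$
and $\<|G|\>\le C$. Define
\[
\mc E_t=\big\<(\eta_t-\rho^\eps_t)\;G*(\eta_t-\rho^\eps_t)\big\>\ge0 .
\]
Since $\<\eta\,G*\eta\>=N^{-2d}\sum_{i,j}G(x_i-x_j)$, in which the terms
$i=j$ are constant,
\begin{align*}
\mc L_N\<\eta\,G*\eta\>&=N^{-2d}\sum_{i\ne j}(h_i+h_j)\,\Delta_NG(x_i-x_j)\\
&=2\<g(\eta)\>\big(\<\eta\>-N^{-d}\big)-2\<\eta\,w(\eta)\> .
\end{align*}
For the other terms use $\mc L_N\eta=\Delta_Ng(\eta)$ and
$\partial_t\rho^\eps=\Delta_N\psi^\eps+o(1)$. Note also that
$\<g(\eta)\>\le C$ and $\<\eta\>-\<\rho^\eps_t\>=o(1)$. We obtain
\begin{equation}
\label{energy}
\begin{split}
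&\tfrac12\E\,\mc E_t+\E\int_0^t\<I_s\>\,ds=\tfrac12\mc E_0+o(1),\\
&I=\eta\,\big(w(\eta)-\psi^\eps\big)-\rho^\eps\big(g(\eta)-\psi^\eps\big).
\end{split}
\end{equation}

\smallskip
\noindent{\it Step 2.}
Let $\kappa_N(k)$ be the eigenvalues of $-\Delta_N$, and
$\kappa(k)=4\pi^2|k|^2$. In Fourier variables,
$\mc E_t=\sum_{k\neq0}|\hat\eta_t(k)-\hat\rho^\eps_t(k)|^2/\kappa_N(k)$.
For $\delta>0$,
\[
\sum_{\kappa_N(k)\ge1/\delta}\frac{|\hat\eta_0(k)|^2}{\kappa_N(k)}
\le2\<\eta_0\,K_\delta*\eta_0\>\le C\omega(\delta)+o(1).
\]
By (I) and (K), it follows that
$\sum_{k\ne0}|\hat m_0(k)|^2/\kappa(k)<\infty$, and that
\[
\mc E_0\to2e(\eps):=\sum_{k\ne0}|\hat m_0(k)|^2
\big(1-e^{-\eps\kappa(k)}\big)^2/\kappa(k).
\]
In particular $e(\eps)\to0$ as $\eps\downarrow0$. As
$I\ge\eta g(\eta)-C_\eps(1+\eta)$, the bound in (b) follows from
\eqref{energy}.

\smallskip
\noindent{\it Step 3.}
Let $dt\,dx\,\Gamma_{t,x}(d\xi)$ be the limit of $\Gamma_N$ along a
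subsequence. Fix a cube $\Lambda\subset\bb Z^d$ containing $0$ and $z$,
and $\zeta\in\bb N_0^\Lambda$. Denote by $\eta^j$ the configuration
without particle $j$. Apply Lemma \ref{l21} to
\[
\chi_j(t,\mb x)=H(t,x_j)\,\mb 1\{\tau_{x_j}\eta^j=\zeta\text{ on }\Lambda\},
\]
with $H$ continuous. For a.e.\ $(t,x)$, the marginal on $\Lambda$ then
satisfies
\begin{equation}
\label{balance}
g(\zeta(0)+1)\,\Gamma_{t,x}(\zeta+\mb 1_{\{0\}})
=g(\zeta(z)+1)\,\Gamma_{t,x}(\zeta+\mb 1_{\{z\}}).
\end{equation}
Thus $\Gamma_{t,x}(\zeta)\prod_yg(\zeta(y))!$ depends only on the number
of particles in $\Lambda$. So $\Gamma_{t,x}$ is exchangeable, and by de
Finetti's theorem it is a mixture of product measures with a random
marginal $\alpha$.

The values of $\zeta$ outside $\{0,z\}$ are arbitrary. Hence
\eqref{balance} says that
\[
g(j+1)\alpha(j+1)\alpha(k)-g(k+1)\alpha(k+1)\alpha(j)
\]
is orthogonal to all polynomials in $\alpha$, and so vanishes a.s. This
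means that $\alpha$ is the marginal of some $\mu_\varphi$:
\[
\Gamma_{t,x}=\int\mu_\varphi\,\lambda_{t,x}(d\varphi).
\]
Under $\mu_\varphi$, the means of $g(\xi(0))$ and $\xi(0)w(\xi(0))$ are
$\varphi$ and $\varphi R(\varphi)$. By Fatou's lemma and Step 2,
$R(\varphi)$, $\varphi$ and $\varphi R(\varphi)$ are integrable with
respect to $dt\,dx\,\lambda_{t,x}(d\varphi)$. In particular,
$\varphi=\Phi(R(\varphi))$ a.e.

\smallskip
\noindent{\it Step 4.}
Split $I$ in \eqref{energy} according to whether $\eta\le B$. As
$N\uparrow\infty$ and then $B\uparrow\infty$, the part $\eta\le B$
converges to
\[
J_t(\eps)=\int_0^t\!\!\int_\T\!\int(\varphi-\psi^\eps)
\big(R(\varphi)-\rho^\eps\big)\,\lambda_{s,x}(d\varphi)\,dx\,ds .
\]
On $\{\eta>B\}$, the contribution of $\rho^\eps(g(\eta)-\psi^\eps)$ is at
most $C_\eps/B$, by the bound in (b). Also, since
$\psi^\eps\le\psi_+\le\lim_kw(k)$, the negative part of
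$w(\eta)-\psi^\eps$ on this set tends to $0$ uniformly as
$B\uparrow\infty$. Let $\mc T(\eps)$ denote the double limit in $N$ and
$B$ appearing in (c). Along the subsequence, we get
\begin{equation}
\label{key}
\tfrac12\limsup_N\E\,\mc E_t+J_t(\eps)\le e(\eps),\qquad
\mc T(\eps)+J_T(\eps)\le e(\eps).
\end{equation}

In case (R), by dominated convergence, $J_t(\eps)$ converges as
$\eps\downarrow0$ to the integral of
$(\varphi-\Phi(\rho))(R(\varphi)-\rho)$. In case (S), $J_t(\eps)$ is at
least the integral of $(\varphi_c-\varphi)(\rho_c-R(\varphi))$. Both
integrands are nonnegative, and vanish only when $\varphi=\psi$.
Therefore \eqref{key} forces $\lambda_{t,x}=\delta_{\psi(t,x)}$, which
proves (b).

Consequently \eqref{key} holds along the full sequence, with
$\liminf_{\eps\to0} J_t(\eps)\ge0$. This gives (c). It also gives the
convergence of each Fourier coefficient of $\pi^N_t$ for fixed $t$. Each
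such coefficient is the sum of a process which is Lipschitz uniformly in
$N$ and a martingale of variance $O(N^{-d})$. This gives (a).
\end{proof}

Let $g^\ell(\xi)$ be the average of $g(\xi(z))$ over
$0<|z|_\infty\le\ell$. By the bound in (b) and $g(k)\le g_1k$, the
variables $g(\xi(z))$ are uniformly integrable under $\Gamma_N$. So (b)
and the law of large numbers yield
\begin{equation}
\label{oneblock}
\lim_{\ell\to\infty}\lim_{N\to\infty}
\int|g^\ell(\xi)-\psi_t^\eps(x)|\,d\Gamma_N
=\|\psi-\psi^\eps\|_{L^1([0,T]\times\T)} ,
\end{equation}
and the right side vanishes as $\eps\downarrow0$.

\begin{lemma}
\label{l32}
For fixed $\eps$,
\[
\lim_{N\to\infty}\E\int_0^T\max_x\Big\{|p_\eps*g(\eta_t)-\psi^\eps_t|(x)
+|p_\eps*\eta_t-\rho_t^\eps|(x)\Big\}\,dt=0 .
\]
\end{lemma}

\begin{proof}
Recall that $p_\eps\to\theta_\eps$ uniformly. The second term is handled
by Proposition \ref{p31}(a). In the first, $g(\eta_t(y))$ may be replaced
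by $g^\ell(\tau_y\eta_t)$ at cost $o(1)$. By \eqref{oneblock}, it may
then be replaced by $\psi_t^{\eps'}(y)$, at a cost which vanishes as
$\ell\uparrow\infty$ and $\eps'\downarrow0$. Finally,
$\theta_\eps*\psi^{\eps'}\to\psi^\eps$ uniformly as $\eps'\downarrow0$.
\end{proof}

\section{Potential estimates}
\label{sec4}

We first propagate (K) in time. Let $U_t=K_\eps*\eta_t$.

\begin{lemma}
\label{l41}
\begin{itemize}
\item[(a)] There is $\Lambda<\infty$, not depending on $\eps$, such that
$\PP(\sup_{t,x}U_t(x)>\Lambda)\le e^{-N^{1/4}}$ for large $N$.
\item[(b)] For each $\eps$ there are random variables $e_N\ge0$ with
$\E e_N\to0$, such that $U_t(x)\le\omega(\eps)+\psi_+t+e_N$ for all $x$
and $t\le T$.
\end{itemize}
\end{lemma}

\begin{proof}
As $\Delta_NK_\eps=p_\eps-N^d\mb 1_{\{0\}}$,
\begin{equation}
\label{Ueq}
U_t(x)+\int_0^tg(\eta_s(x))\,ds=U_0(x)+\int_0^tp_\eps*g(\eta_s)(x)\,ds
+\mc M_t(x),
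\end{equation}
where $\mc M(x)$ is a martingale. The first two terms on the right have
a sum bounded by a deterministic constant, say $\Lambda_\eps-2$. Let
$\tau$ be the first time at which
$\int_0^tg(\eta_s(y))ds=\Lambda_\eps$ for some $y$.

By \eqref{green}, the jumps of $\mc M(x)$ are at most
$N^{-d}K_\eps(0)\le C/N$. Its predictable quadratic variation up to
$\tau$ is at most
\[
2\Lambda_\eps N^{-d}\<K_\eps\,(-\Delta_NK_\eps)\>
\le2\Lambda_\eps N^{-d}K_\eps(0)\le C_\eps/N .
\]
Freedman's inequality states that a martingale with jumps at most $c$
and predictable quadratic variation at most $v$ exceeds $a$ with
probability at most $e^{-a^2/2(v+ca)}$. Hence, outside an event of
probability $2N^de^{-c_\eps\sqrt N}$, all the $|\mc M_t(x)|$ are at most
$N^{-1/4}$ up to $\tau\wedge T$. The left side of \eqref{Ueq} is then at
most $\Lambda_\eps-1$, and so $\tau>T$.

Taking $\eps=1$ and using $K_\eps\le K_1$ gives (a). Part (b) follows
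from \eqref{Ueq} and Lemma \ref{l32}, since $U\le Cn$ on the exceptional
event.
\end{proof}

For a symmetric kernel $H$, let $F^H=N^{-d}\sum_jH(X-X^j)$, where $j$
runs over the particles other than the tagged one. Then
\begin{equation}
\label{pair}
\mc L_NF^H=N^{-d}\sum_j\big(h(\eta(X))+h_j\big)\,\Delta_NH(X-X^j).
\end{equation}
Write $F_t$ for this process when $H=K_\eps$, so that
$0\le F_t\le U_t(X_t)$. By \eqref{pair},
\begin{equation}
\label{Feq}
F_t=F_0+\int_0^t\big(\mf b_s+h_s\mf c_s-2w_s\big)\,ds+M_t ,
\end{equation}
where $M$ is a martingale and
\[
\mf b=N^{-d}\sum_jh_j\,p_\eps(X-X^j),\qquad
\mf c=N^{-d}\sum_jp_\eps(X-X^j).
\]
Both lie in $[0,C_\eps]$. By Lemma \ref{l32},
\begin{equation}
\label{bc}
\int_0^T\big\{|\mf b_s-\psi^\eps_s(X_s)|+|\mf c_s-\rho_s^\eps(X_s)|\big\}\,ds
\to0\quad\text{in }L^1(\PP)\text{ and in }L^1(\Pb).
\end{equation}

The next lemma shows that the prescribed particle is neither permanently
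trapped nor permanently alone.

\begin{lemma}
\label{l42}
Let $\beta=\psi_-/(3\psi_+)$. For $0<s<t\le T$,
\begin{align}
\lim_{\delta\to0}\limsup_{N\to\infty}\PP(A_t-A_s<\delta)&\le2s/(t-s),
\label{nt}\\
\lim_{\delta\to0}\limsup_{N\to\infty}\PP(W_t-W_s<\delta)&\le3(s/t)^\beta.
\label{nl}
\end{align}
\end{lemma}

\begin{proof}
{\it Step 1.}
Let $\tau=t\wedge\inf\{v\ge s:A_v-A_s=\delta\}$. Since
$\lim_kw(k)\ge\psi_+$ and $h>0$, there is $C$ such that
$w(k)\ge\frac34\psi_+-Ch(k)$ for all $k\ge1$. By \eqref{Feq}, \eqref{bc}
and Lemma \ref{l41}(b),
\[
0\le\E F_\tau\le\omega(\eps)+\psi_+s+\big(\psi_+-\tfrac32\psi_+\big)\E[\tau-s]
+C_\eps\delta+o(1).
\]
Also $\PP(A_t-A_s<\delta)\le\E[\tau-s]/(t-s)$. Let $N\uparrow\infty$,
$\delta\downarrow0$ and $\eps\downarrow0$ to get \eqref{nt}.

\smallskip
\noindent{\it Step 2.}
Now let $\tau=t\wedge\inf\{v\ge s:W_v-W_s=\delta\}$, with $\delta\le1$.
We claim that, with $C$ independent of $\eps$ and $\delta$,
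\begin{equation}
\label{Fsmall}
\E\int_s^\tau F_v\,dv\le C(\eps+\delta)+o(1).
\end{equation}
Take $H=\int_0^\eps K_a\,da$. Then $0\le H\le\eps K_\eps$ and
$\Delta_NH=K_\eps-\eps N^d\mb 1_{\{0\}}$. By \eqref{pair}, the drift of
$F^H$ is at least $h_vF_v-2\eps w_v$. Hence
\[
\E\int_s^\tau h_vF_v\,dv\le\eps\,\E F_\tau+2\eps\delta .
\]
When the particle is alone at its site, $h_v=g(1)$. The time in
$[s,\tau]$ during which it is not alone is at most $2\delta/g_0$. As
$\E\sup_vF_v\le\Lambda+o(1)$, the claim follows.

\smallskip
\noindent{\it Step 3.}
Take $\eps$ so small that $\omega(\eps)\le\psi_+s$. For $v\ge s$, let
\[
\Theta_v=v^{\beta-1}(3\psi_+v-F_v).
\]
By Lemma \ref{l41}(b), $\Theta_v\ge\psi_+v^\beta-s^{\beta-1}e_N$. By
\eqref{Feq}, the drift of $\Theta$ is
\[
v^{\beta-1}\big[\psi_--\mf b_v-h_v\mf c_v+2w_v+(1-\beta)F_v/v\big].
\]
Using \eqref{bc}, $\psi^\eps\ge\psi_-$ and \eqref{Fsmall}, we obtain
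\[
\psi_+t^\beta\,\PP(\tau=t)\le\E\,\Theta_\tau+o(1)
\le3\psi_+s^\beta+C_s(\eps+\delta)+o(1).
\]
Letting $\delta$ and $\eps$ tend to $0$ proves \eqref{nl}.
\end{proof}

\section{``Local'' replacement for a random particle}
\label{sec5}

The local function which can be replaced directly is $w$, rather than
$h$. Indeed, $w$ averages to $\psi$ both in the fluid and in a large
pile. Identity \eqref{Feq} then converts this into a statement about
$h$.

\begin{lemma}
\label{l51}
We have
\[
\lim_{\eps\to0}\,\sup_{t\le T}\,\limsup_{N\to\infty}
\Eb\Big|\int_0^t\{w_s-\psi^\eps_s(X_s)\}\,ds\Big|=0 .
\]
Moreover,
$\lim_{L\to\infty}\limsup_N\Eb\int_0^Tw_s\mb 1\{w_s>L\}\,ds=0$.
\end{lemma}

\begin{proof}
Let $\xi=\tau_X\eta$ and $k=\xi(0)$. Under $ds\,d\Pb$, the triple
$(s,X_s,\xi_s)$ has law $(N^d/n)\,\xi(0)\,d\Gamma_N$. Write
\begin{align*}
w(k)-\psi^\eps={}&\big[w(k)\mb 1\{k\le B\}-g^\ell(\xi)\mb 1\{k<B\}\big]
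+(g^\ell(\xi)-\psi^\eps)\mb 1\{k<B\}\\
&-\psi^\eps\mb 1\{k=B\}+(w(k)-\psi^\eps)\mb 1\{k>B\}.
\end{align*}
We take the limits in the order $N$, $\ell$, $B$, $\eps$.

The first term is an average over $z\ne0$ of
$D=w(k)\mb 1\{k\le B\}-g(\xi(z))\mb 1\{k<B\}$. Let $D^i$ be this
function evaluated at particle $i$. Then
\[
\Eb\Big|\int_0^tD_s\,ds\Big|
=\frac1n\,\E\max_{\sigma\in\{\pm1\}^n}\int_0^t\sum_i\sigma_iD^i_s\,ds .
\]
Now $\sum_i\sigma_iD^i$ has the form \eqref{curr}, with
\[
\chi_j(\mb x)=\mb 1\{\eta(x_j)\le B\}\sum_{i\ne j}\sigma_i\mb 1\{x_i=x_j\},
\qquad|\chi_j|\le B .
\]
So this term vanishes by Lemma \ref{l21}.

For the second term, use Proposition \ref{p31}(b). Under $\mu_\psi$,
$\xi(0)$ is independent of $g^\ell(\xi)$, and its mean $R(\psi)$ is
bounded. As in \eqref{oneblock}, the contribution is at most
$C\|\psi-\psi^\eps\|_{L^1}$, with $C$ independent of $B$. The third term
contributes at most $C\int\!\!\int B\mu_{\psi(s,x)}(\xi(0)=B)\,dx\,ds$,
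which vanishes as $B\uparrow\infty$ by dominated convergence. The fourth
is controlled by Proposition \ref{p31}(c).

The last assertion is trivial if $\varphi_c<\infty$. Otherwise
$w(k)\le2|w(k)-\psi^\eps|$ for all large $k$, uniformly in $\eps$, and it
follows from Proposition \ref{p31}(c).
\end{proof}

\subsection{Proof of Theorem \ref{th4}}

By \eqref{Feq} and \eqref{bc}, up to an error which vanishes in
$L^1(\Pb)$,
\[
\int_0^t\rho^\eps_s(X_s)\,dA_s-\int_0^t\psi_s^\eps(X_s)\,ds
=F_t-F_0-M_t+2\int_0^t\{w_s-\psi^\eps_s(X_s)\}\,ds .
\]
In view of Lemma \ref{l51}, it remains to show that $F$ and $M$ are
small.

Both $\Eb[\mf b_s]$ and $\Eb[h_s\mf c_s]$ equal
$n^{-1}N^{-d}\,\E\sum_{i\ne j}h_j\,p_\eps(X^i_s-X_s^j)$. Taking
expectations in \eqref{Feq} therefore gives
\[
\Eb F_t=\Eb F_0+2\,\Eb\int_0^t(\mf b_s-w_s)\,ds .
\]
By (K), \eqref{bc} and Lemma \ref{l51},
\begin{equation}
\label{Fmean}
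\lim_{\eps\to0}\,\sup_{t\le T}\,\limsup_{N\to\infty}\Eb F_t=0 .
\end{equation}

Next, apply It\^o's formula to $F^2$ and drop the nonnegative terms
$F_0^2$ and $F(\mf b+h\mf c)$. With Lemma \ref{l41}(a), we get for every
$L$ that
\begin{align*}
\Eb M_t^2&\le\Eb F_t^2+4\,\Eb\int_0^tF_sw_s\,ds\\
&\le\Lambda\,\Eb F_t+4L\int_0^t\Eb F_s\,ds
+4\Lambda\,\Eb\int_0^Tw_s\mb 1\{w_s>L\}\,ds+o(1).
\end{align*}
Let $N\uparrow\infty$, $\eps\downarrow0$ and $L\uparrow\infty$. The right
side vanishes by \eqref{Fmean} and Lemma \ref{l51}. \qed

\section{Two-replica estimate}
\label{sec6}

Let $\mc H=\sigma(\eta_t:t\le T)$. Given $\mc H$, the tagged particle is
a Markov chain. Whenever a particle jumps from its current site $x$, it
is the one which jumps with probability $1/\eta_{t-}(x)$, independently
of the past. This conditional chain carries the measure $\eta_s$ to the
measure $\eta_t$ for $s\le t$. Under $\Pb$, $X$ is the same chain started
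from $\eta_0/n$, so its law at time $t$ is $\eta_t/n$.

On occupied sites, define
\[
u_t(x)=\frac{\PP(X_t=x\mid\mc H)}{\eta_t(x)} .
\]
This depends only on the path of $\eta$ up to time $t$, and
$\sum_x\eta_t(x)u_t(x)=1$.

\begin{proposition}
\label{p61}
For every $0<t\le T$, the sequence $N^du_t(X_t)$ is tight under $\PP$.
\end{proposition}

\begin{proof}
We show, by induction on $k=0,\dots,d$, that $N^ku_t(X_t)$ is tight for
every $t>0$. The case $k=0$ is trivial. Assume the claim for some $k<d$,
and fix $t$ and $\gamma>0$.

\smallskip
\noindent{\it Step 1.}
By Lemma \ref{l42}, choose $t_1<t$, then $0<t_0<t_1$, and then
$\delta>0$, such that for large $N$
\[
\PP(W_t-W_{t_1}<\delta)\le\gamma,\qquad
\PP(A_{t_1}-A_{t_0}<\delta)\le\gamma .
\]
By the induction hypothesis, choose $L$ such that
$\mc G_0=\{u_{t_0}(X_{t_0})\le LN^{-k}\}$ has probability at least
$1-\gamma$. Since the conditional chain carries $\eta_{t_0}$ to
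$\eta_v$,
\begin{equation}
\label{maxp}
\PP(X_v=x,\ \mc G_0\mid\mc H)\le LN^{-k}\eta_v(x),\qquad v\ge t_0 .
\end{equation}
Let $\mc G=\mc G_0\cap\{A_{t_1}-A_{t_0}\ge\delta\}$, and set
$q_v(x)=\PP(X_v=x,\ \mc G\mid\mc H)$. In Steps 2 and 3 we prove that
\begin{equation}
\label{L2}
\E\int_{t_1}^t\sum_{x:\,\eta_v(x)\ge1}q_v(x)^2\,
\frac{w(\eta_v(x))}{\eta_v(x)}\,dv\le C\,N^{-k-1},
\end{equation}
where $C$ may now depend on $\delta$ and $L$.

\smallskip
\noindent{\it Step 2.}
Let $X'$ be a copy of $X$, conditionally independent of it given
$\mc H$. Primes denote the corresponding quantities for $X'$. The triple
$(\eta,X,X')$ is Markov. Consider $Z=X-X'$.

If $Z\ne0$, the two copies cannot jump together, and $Z$ jumps to each
neighbor at rate $N^2(h_v+h_v')$. Suppose $Z=0$, with $j$ particles at
the common site. A jump from that site moves $X$ but not $X'$ with
probability $j^{-1}(1-j^{-1})$, and conversely. So $Z$ jumps to each
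neighbor at rate $2N^2w(j)/j$. In all cases $Z$ has generator
$\alpha_v\Delta_N$, where
\[
\alpha_v=(h_v+h'_v)\mb 1\{Z_v\ne0\}
+\frac{2w_v}{\eta_v(X_v)}\mb 1\{Z_v=0\}\le2g_1 .
\]
By the random time change theorem, $Z_v=S(\mc A_v)$ with
$\mc A_v=\int_0^v\alpha$. Here $S$ is the simple random walk, with
respect to a filtration in which the $\mc A_v$ are stopping times. By
conditional independence, the left side of \eqref{L2} equals
\begin{equation}
\label{loct}
\frac12\,\E\Big[\mb 1_{\mc G\cap\mc G'}
\int_{\mc A_{t_1}}^{\mc A_t}\mb 1\{S_a=0\}\,da\Big].
\end{equation}

\smallskip
\noindent{\it Step 3.}
We have $\alpha_v\ge h_v$, except when the two copies coincide at a site
with one particle. Let $J$ be the time spent in such states during
$[t_0,t_1]$. Then $\mc A_{t_1}\ge A_{t_1}-A_{t_0}-g_1J$. Hence
\[
\mc G\cap\mc G'\subset\{\mc A_{t_1}\ge\delta/2\}\cup\mc K,\qquad
\mc K=\mc G_0\cap\mc G_0'\cap\{J\ge\delta/(2g_1)\}.
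\]
The first event contributes to \eqref{loct} at most
$\int_{\delta/2}^{\delta+2g_1T}P(S_a=0)\,da\le CN^{-d}$.

For the second, \eqref{maxp} gives
\[
\E[J\,\mb 1_{\mc G_0\cap\mc G'_0}]
=\E\int_{t_0}^{t_1}\sum_{x:\,\eta_v(x)=1}
\PP(X_v=x,\ \mc G_0\mid\mc H)^2\,dv\le TLN^{-k}.
\]
So $\PP(\mc K)\le CN^{-k}$. The event $\mc K$ is determined at time
$t_1$. By the strong Markov property of $S$ and \eqref{green}, it
contributes at most $CN^{-k}\cdot N^{-1}$. As $k<d$, this proves
\eqref{L2}.

\smallskip
\noindent{\it Step 4.}
Let $\mc B=\{u_t(X_t)>L'N^{-k-1}\}$. Since $\sum_x\eta_t(x)u_t(x)=1$, we
have $n\,\Pb(\mc B)\le N^{k+1}/L'$. For $t_1\le v\le t$, let $f_v(x)$ be
the probability of $\mc B\cap\{W_t-W_v\le\delta\}$ for the conditional
chain started from $x$ at time $v$. Along every path,
\[
\int_{t_1}^tw_v\,\mb 1\{W_t-W_v\le\delta\}\,dv=\min\{\delta,W_t-W_{t_1}\}.
\]
Apply this identity under $\PP$ and under $\Pb$, with the conditional
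Markov property at time $v$. We get
\begin{gather*}
\delta\,\PP\big(\mc B\cap\mc G\cap\{W_t-W_{t_1}\ge\delta\}\big)
\le\E\int_{t_1}^t\sum_xq_v(x)\,w(\eta_v(x))\,f_v(x)\,dv,\\
\E\int_{t_1}^t\sum_x\eta_v(x)\,w(\eta_v(x))\,f_v(x)\,dv
\le\delta\,n\,\Pb(\mc B)\le\delta N^{k+1}/L' .
\end{gather*}
By the Schwarz inequality, \eqref{L2} and $f_v^2\le f_v$, the right side
of the first line is at most $C/\sqrt{L'}$. Therefore
$\limsup_N\PP(\mc B)\le3\gamma+C/\sqrt{L'}$, with $C$ independent of
$L'$. Letting $L'\uparrow\infty$ and then $\gamma\downarrow0$ completes
the induction.
\end{proof}

\subsection{Proof of Theorem \ref{th5}}

Let $f(x)$ be the expectation of $\Psi$ for the conditional chain started
from $x$ at time $t$. Then
\[
\E\Psi=\E\sum_x\eta_t(x)u_t(x)f(x),\qquad
\Eb\Psi=\frac1n\,\E\sum_x\eta_t(x)f(x).
\]
Splitting the first sum according to whether $nu_t(x)>L$ gives
\[
\E\Psi\le\PP(nu_t(X_t)>L)+L\,\Eb\Psi .
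\]
Since $n\le CN^d$, Proposition \ref{p61} concludes the proof. \qed

\section{The limit processes}
\label{sec7}

For measurable uniformly elliptic diffusion matrices, uniqueness in law
can fail \cite{Na}. The coefficient in \eqref{sde} is scalar, and this
allows the two-copy argument to be used once more.

\begin{lemma}
\label{l71}
Let $D:[0,T]\times\T\to[D_-,D_+]$ be Borel, with $0<D_-\le D_+<\infty$.
From each starting point, the martingale problem for $D(t,x)\Delta$ has
at most one solution.
\end{lemma}

\begin{proof}
Let $Y$ be a solution from $(0,y_0)$, and $Y'$ an independent copy. Then
$Y-Y'$ is a Brownian motion with generator $\Delta$, run with a clock
whose speed lies in $[2D_-,2D_+]$. Denote by $P_t$ the law of $Y_t$. For
$s>0$,
\[
\int_s^T\|\theta_\eps*P_t\|_{L^2}^2\,dt
=\int_s^TE\,\theta_{2\eps}(Y_t-Y_t')\,dt
\le\frac1{2D_-}\int_{2D_-s}^{2D_+T}\theta_{2\eps+a}(0)\,da ,
\]
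which is bounded in $\eps$. So $dt\,P_t(dx)$ has a density $P$ in
$L^2([s,T]\times\T)$.

Fix a smooth $f$, and smooth $D_j$ with values in $[D_-,D_+]$ converging
to $D$ a.e. Let $v_j$ solve
\[
\partial_tv_j+D_j\Delta v_j=-f,\qquad v_j(T,\cdot)=0 .
\]
Multiplying by $\Delta v_j$ and integrating gives
$\|\Delta v_j\|_{L^2}\le\|f\|_{L^2}/D_-$. Also
$|v_j|\le T\|f\|_\infty$. The Krylov--Safonov estimate \cite{KS} bounds a
H\"older norm of $v_j$ on $[0,T/2]\times\T$ in terms of $d$, $T$, $D_\pm$
and $\|f\|_\infty$ only. So a subsequence, chosen independently of $Y$,
converges uniformly there to a continuous $v$.

By It\^o's formula, for $0<s\le T/2$,
\[
\Big|E\,v_j(s,Y_s)-E\int_s^Tf(t,Y_t)\,dt\Big|
\le\|(D-D_j)P\|_{L^2([s,T]\times\T)}\,\|\Delta v_j\|_{L^2},
\]
and this vanishes as $j\uparrow\infty$. Letting $s\downarrow0$ yields
$E\int_0^Tf(t,Y_t)\,dt=v(0,y_0)$. Hence all solutions have the same
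one-dimensional marginals. The argument applies from every space-time
starting point. Uniqueness in law then follows by the usual conditioning
argument \cite[Theorem 6.2.3]{SV}.
\end{proof}

The last lemma is a standard property of measures in the Kato class.

\begin{lemma}
\label{l72}
Assume (S). The limit \eqref{pcaf} exists in probability, locally
uniformly in $a$. It is continuous, and $\mathsf T(a)-\rho_ca$ is
nondecreasing.
\end{lemma}

\begin{proof}
By (I) and (K), $\int_0^\eps\theta_u*m_0\,du\le\omega(\eps)$ everywhere.
In particular, $E\,\mathsf T^\eps(a)\le C(1+a)$. For $\eps<\eps'$, let
$f=\int_\eps^{\eps'}\theta_u*m_0\,du$, so that
$\|f\|_\infty\le\omega(\eps')$ and
$\Delta f=(\theta_{\eps'}-\theta_\eps)*m_0$. Then
\[
\mathsf T^\eps(a)-\mathsf T^{\eps'}(a)=f(\mathsf B_0)-f(\mathsf B_a)+M_a ,
\]
with $M$ a martingale. It\^o's formula for $f^2$ gives
\[
EM_a^2\le\|f\|_\infty^2
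+2\|f\|_\infty E[\mathsf T^\eps(a)+\mathsf T^{\eps'}(a)].
\]
By Doob's inequality, $\mathsf T^\eps$ is Cauchy in $L^2$ for the uniform
norm on compact intervals. The last assertion holds because
$\theta_\eps*m_0\ge\rho_c$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} Armend\'ariz, I., Loulakis, M.: Thermodynamic limit for the
invariant measures in supercritical zero range processes. Probab. Theory
Related Fields {\bf 145} (2009).

\bibitem{BS} Bolthausen, E., Sznitman, A.-S.: On the static and dynamic
points of view for certain random walks in random environment. Methods
Appl. Anal. {\bf 9} (2002).

\bibitem{BC} Br\'ezis, H., Crandall, M. G.: Uniqueness of solutions of
the initial-value problem for $u_t-\Delta\varphi(u)=0$. J. Math. Pures
Appl. {\bf 58} (1979).

\bibitem{CY} Chang, C.-C., Yau, H.-T.: Fluctuations of one-dimensional
Ginzburg--Landau models in nonequilibrium. Comm. Math. Phys. {\bf 145}
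(1992).

\bibitem{Ev} Evans, M. R.: Phase transitions in one-dimensional
nonequilibrium systems. Braz. J. Phys. {\bf 30} (2000).

\bibitem{FS} Funaki, T., Spohn, H.: Motion by mean curvature from the
Ginzburg--Landau $\nabla\phi$ interface model. Comm. Math. Phys.
{\bf 185} (1997).

\bibitem{GSS} Grosskinsky, S., Sch\"utz, G. M., Spohn, H.: Condensation
in the zero range process: stationary and dynamical properties. J. Stat.
Phys. {\bf 113} (2003).

\bibitem{HLS} Hudiani, M., Landim, C., Sethuraman, S.: Singular
diffusion limit of a tagged particle in zero range processes with
Sinai-type random environment. arXiv:2502.17365.

\bibitem{Ja} Jankowski, H.: Nonequilibrium density fluctuations for the
zero range process with colour. arXiv:math/0607505.

\bibitem{JLS1} Jara, M., Landim, C., Sethuraman, S.: Nonequilibrium
fluctuations for a tagged particle in mean-zero one-dimensional
zero-range processes. Probab. Theory Related Fields {\bf 145} (2009).

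\bibitem{JLS2} Jara, M., Landim, C., Sethuraman, S.: Nonequilibrium
fluctuations for a tagged particle in one-dimensional sublinear
zero-range processes. Ann. Inst. H. Poincar\'e Probab. Statist.
{\bf 49} (2013).

\bibitem{KL} Kipnis, C., Landim, C.: {\it Scaling Limits of Interacting
Particle Systems.} Springer, 1999.

\bibitem{KV} Kipnis, C., Varadhan, S. R. S.: Central limit theorem for
additive functionals of reversible Markov processes and applications to
simple exclusions. Comm. Math. Phys. {\bf 104} (1986).

\bibitem{KG} Koutsimpela, A., Grosskinsky, S.: Tagged particles and
size-biased dynamics in mean-field interacting particle systems.
arXiv:2403.18179.

\bibitem{KS} Krylov, N. V., Safonov, M. V.: A certain property of
solutions of parabolic equations with measurable coefficients. Izv.
Akad. Nauk SSSR Ser. Mat. {\bf 44} (1980).

\bibitem{LS} Loulakis, M., Stamatakis, M. G.: Generalized Young measures
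and the hydrodynamic limit of condensing zero range processes.
arXiv:1910.00493.

\bibitem{Na} Nadirashvili, N.: Nonuniqueness in the martingale problem
and the Dirichlet problem for uniformly elliptic operators. Ann. Scuola
Norm. Sup. Pisa {\bf 24} (1997).

\bibitem{QRV} Quastel, J., Rezakhanlou, F., Varadhan, S. R. S.: Large
deviations for the symmetric simple exclusion process in dimensions
$d\ge3$. Probab. Theory Related Fields {\bf 113} (1999).

\bibitem{Re} Rezakhanlou, F.: Propagation of chaos for symmetric simple
exclusions. Comm. Pure Appl. Math. {\bf 47} (1994).

\bibitem{Sa} Saada, E.: Processus de zero-range avec particule
marqu\'ee. Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 26} (1990).

\bibitem{St} Stamatakis, M. G.: Hydrodynamic limit of mean zero
condensing zero range processes with sub-critical initial profiles.
J. Stat. Phys. {\bf 158} (2015).

\bibitem{SV} Stroock, D. W., Varadhan, S. R. S.: {\it Multidimensional
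Diffusion Processes.} Springer, 1979.

\bibitem{Va} V\'azquez, J. L.: {\it The Porous Medium Equation:
Mathematical Theory.} Oxford University Press, 2007.

\end{thebibliography}

\end{document}
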